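# The exact dimension threshold and efficiency bound for inference on projection parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how large the dimension $d$ can be for $\sqrt n$-inference on a coefficient of the best linear predictor, when no regression model is assumed. The best previous sufficient condition was $d\log^2 n=o(n)$. Under $4+\epsilon$ moments, the answer is governed by a fourth-moment dimension $d_*$, with $d\le d_*\le Cd$. If $\limsup d_*/n<1$, we compute the local asymptotic minimax risk exactly. We attain it with an asymptotically normal estimator that has a consistent standard error. If $\liminf d_*/n\ge1$ and the law is nondegenerate, no estimator is uniformly $\sqrt n$-consistent even on a shrinking neighbourhood of that law. The threshold can lie well below $d=n$: for multivariate $t_6$ covariates it is $d=n/2$.

## 1. Introduction

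Let $Z_i=(X_i,Y_i)$, $i\le n$, be i.i.d. from a law $P$ on $\mathbb R^d\times\mathbb R$, with $\Sigma=\mathbb E XX^\top$ invertible. The projection parameter is $\beta=\Sigma^{-1}\mathbb E[XY]$. We want confidence intervals of length $O(n^{-1/2})$ for a contrast $\theta=\theta(P)=c^\top\beta$. How large can $d$ be, and what is the smallest possible variance?

**Previous results.** Under misspecification, least squares can have bias of order $d/n$, and sandwich intervals are justified only for $d\ll n^{1/2}$ [11]. Bias correction extends this range.

- Chang, Kuchibhotla and Rinaldo [6] reached $d\ll n^{2/3}$, up to logarithms, and proposed higher-order corrections to go further. The jackknife reaches the same scale [12].
- Higher-order influence function estimators [16] handle the related bilinear forms for $d\lesssim n/\log^3 n$, under boundedness assumptions [13, 14].
- The best result I know is that of Chang and Kuchibhotla [5]: asymptotic normality when $d\log^2(en)=o(n)$, under fourth moments.

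The results I know for $d$ proportional to $n$ assume an exact or approximate regression model [4, 7, 15]. In particular, Lu [15] finds the minimax rate in the well-specified linear model with $d>n$.

**What is new.** We treat proportional dimension without any model. We identify the exact threshold for $\sqrt n$-estimation. Below it, we find the exact efficiency bound, which exceeds the sandwich variance. Both statements hold locally around each law, not only in the worst case over a class.

Our estimator is a U-statistic version of a truncated Neumann series, as in [7, 10, 13]. There are two new tools. One is a variance bound for such statistics with the exact exponential rate (Section 3). The other turns the variance of higher-order influence functions into a minimax lower bound with the sharp constant (Section 6).

## 2. Results

The objects $P,d,c$ may depend on $n$. The sequences are arbitrary, so the conclusions are uniform over the laws satisfying the assumptions. All procedures are homogeneous in $c$, so we normalize $c^\top\Sigma^{-1}c=1$. Put
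$$W=\Sigma^{-1/2}X,\quad a=\Sigma^{-1/2}c,\quad \alpha=a^\top W,\quad \varepsilon=Y-X^\top\beta,\quad U=(W,\varepsilon)\in\mathbb R^{d+1}.$$
We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm and $\|\cdot\|_r$ for the $L^r$ norm. The standing assumption is:

**(M)** For fixed $q>4$ and $K\ge1$, $\ \|v^\top U\|_q\le K|v|$ for all $v\in\mathbb R^{d+1}$.

Define
$$d_*=\sup_{\|A\|_F=1}\mathbb E\,(W^\top AW)^2 .$$
Taking $A=I/\sqrt d$ gives $d_*\ge d$. Diagonalizing a symmetric $A$ and using Minkowski's inequality gives $d_*\le K^4d$.

Let $\mathcal K$ be the integral operator on $L^2(P)$ with kernel $(x^\top\Sigma^{-1}x')^2/n$. It equals $n^{-1}\Psi\Psi^*$, where $\Psi A=W^\top AW$. So it is positive semidefinite with norm $d_*/n$. Set
$$v_1=\mathbb E\,\alpha^2\varepsilon^2,\qquad v_j=\langle\alpha^2,\mathcal K^{j-1}\varepsilon^2\rangle+\langle\alpha\varepsilon,\mathcal K^{j-1}\alpha\varepsilon\rangle\quad(j\ge2),$$
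and $V_J=\sum_{j\le J}v_j$. Here $v_1$ is the sandwich variance, and
$$0\le v_j\le 2K^4(d_*/n)^{j-1}.\tag{1}$$
When $d_*<n$, the full series is
$$V=\big\langle\alpha^2,(I-\mathcal K)^{-1}\varepsilon^2\big\rangle+\big\langle\alpha\varepsilon,\mathcal K(I-\mathcal K)^{-1}\alpha\varepsilon\big\rangle .$$

**The estimator.** Fix a symmetric matrix $\Omega$, a vector $b_0$ and an integer $m$. For a tuple $\mathbf i=(i_1,\dots,i_m)$ of distinct indices, run
$$b_l=b_{l-1}+\Omega X_{i_l}(Y_{i_l}-X_{i_l}^\top b_{l-1}),\qquad l=1,\dots,m,$$
and put $\theta_{\mathbf i}=c^\top b_m$. Define
$$\hat\theta=\operatorname*{ave}_{\mathbf i}\theta_{\mathbf i},\qquad \hat V=n\Big(\hat\theta^2-\operatorname*{ave}_{\mathbf i\cap\mathbf i'=\emptyset}\theta_{\mathbf i}\theta_{\mathbf i'}\Big).$$
Thus $\hat V/n$ is the unbiased variance estimator of a U-statistic [19]. For $\rho<1$ and a constant $C_\rho$ given in Section 5, we require:

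**(S)** For some $\lambda=\lambda_n>0$,
$$\lambda I\preceq\Sigma^{1/2}\Omega\Sigma^{1/2}\preceq I,\qquad |\Sigma^{1/2}(b_0-\beta)|\le n,\qquad C_\rho\lambda^{-1}\log n\le m\le n^{1/10}.$$

No consistent pilot estimate is needed. For example, suppose that $\mathbb EY^2\le n^2$ and that the spectrum of $\Sigma$ lies in $[Ln^{-1/11},L]$ for a known $L$. Then $\Omega=I/L$, $b_0=0$ and $m=\lfloor n^{1/10}\rfloor$ satisfy (S) for large $n$.

**Theorem 1 (inference below the threshold).** Assume (M), (S) and $d_*\le\rho n$ for a fixed $\rho<1$. Then
$$n\,\mathbb E(\hat\theta-\theta)^2=V+o(1),\qquad \mathbb E|\hat V-V|\to0 .$$
If also $\liminf V>0$, then $\sqrt n(\hat\theta-\theta)/\hat V^{1/2}\Rightarrow N(0,1)$.

For the lower bound we use the shrinking neighbourhood
$$\mathcal N=\{Q\ll P:\ |dQ/dP-1|\le 1/\log n\}.$$
Estimators in the lower bound may depend on $P$.

**Theorem 2 (local lower bound).** Assume (M) and $d=O(n)$. For every fixed $J$ and every sequence of estimators $T$,
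$$\sup_{Q\in\mathcal N}n\,\mathbb E_Q(T-\theta(Q))^2\ge V_J-o(1).$$
If $\liminf V_J>0$, then also
$$\sup_{Q\in\mathcal N}Q^n\Big(|T-\theta(Q)|\ge\tfrac13\sqrt{V_J/n}\Big)\ge\tfrac14-o(1).$$

To make the series diverge at $d_*=n$ we use a nondegeneracy condition:

**(N)** For a fixed $\kappa>0$, $\ \mathbb E[\varepsilon^2WW^\top]\succeq\kappa I$ and $\mathbb E[\alpha^2WW^\top]\succeq\kappa I$.

The first half is assumed in [6]. The second half excludes, for example, a contrast that concerns only a separate low-dimensional stratum of the population.

**Corollary 3 (threshold and efficiency).** Assume (M) and $d=O(n)$. Let
$$\mathcal R_n=\inf_T\sup_{Q\in\mathcal N}n\,\mathbb E_Q(T-\theta(Q))^2.$$

(a) If $\limsup d_*/n<1$, then $\mathcal R_n=V+o(1)$. The estimator $\hat\theta$ attains this value whenever (S) holds throughout $\mathcal N$.

(b) If $\liminf d_*/n\ge1$ and (N) holds, then $\mathcal R_n\to\infty$. No estimator has error $O_P(n^{-1/2})$ uniformly on $\mathcal N$. No interval has both asymptotic coverage $95\%$ and length $O_P(n^{-1/2})$ uniformly on $\mathcal N$.

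Condition (S) can be removed by setting aside $O(d)$ observations.

**Corollary 4 (arbitrary $\Sigma$ and $\beta$).** Assume (M). There is an integer $C_0=C_0(K)$ with the following property. Construct $\Omega,b_0$ from $3(C_0d+\lceil\sqrt n\rceil)$ observations as in Section 7. Compute $\hat\theta,\hat V$ from the remaining $n'$ observations, with $m$ a sufficiently large multiple of $\log n$.

(a) If $d_*+3C_0d\le\rho n$ for a fixed $\rho<1$, and $\liminf v_1>0$, then $\sqrt{n'}(\hat\theta-\theta)/\hat V^{1/2}\Rightarrow N(0,1)$ and $\hat V=O_P(1)$. This covers all $d\le c(K)\,n$, for a constant $c(K)>0$.

(b) If $d=o(n)$, then $\sqrt n(\hat\theta-\theta)=n^{-1/2}\sum_i\alpha_i\varepsilon_i+o_P(1)$. Here $q=4$ suffices.

**Examples.** If $W$ has independent centred coordinates, then $d_*=d+O(1)$, and the threshold is $d=n$.

If $W=RG$ with $G\sim N(0,I)$ and $R$ an independent scalar, then $d_*=(d+2)\,\mathbb ER^4$. With independent centred noise of variance $\sigma^2$, one finds $V=\sigma^2/(1-d_*/n)$.

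For multivariate $t_\nu$ covariates, $\nu>4$, the threshold is therefore $d/n=(\nu-4)/(\nu-2)$. Take $\nu=6$, $d=0.6n$ and an exact linear model with Gaussian noise. Least squares is $\sqrt n$-consistent at this law. Yet no estimator keeps that rate uniformly when the law is perturbed by a likelihood ratio $1+o(1)$.

**Notation for the proofs.** A kernel $h\in L^2(P^j)$ is *canonical* if it integrates to zero in each argument. Write $h^\pi$ for $h$ with its arguments permuted by $\pi$, and $\operatorname{sym}h$ for the average of the $h^\pi$. Put
$$[h]^2=\sum_\pi\langle h,h^\pi\rangle=j!\,\|\operatorname{sym}h\|_2^2\le j!\,\|h\|_2^2 .$$
Let $\mathbb Uh$ be the average of $h$ over the $(n)_j=n(n-1)\cdots(n-j+1)$ tuples of distinct observations. For canonical $h$,
$$\mathbb E|\mathbb Uh|^2=[h]^2/(n)_j,\tag{2}$$
and canonical statistics of different orders are orthogonal. Throughout, $n$ is sufficiently large.

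## 3. The variance of a chain

This section uses only $q=4$. Let $M=\mathbb EUU^\top$ and $\Xi=UU^\top-M$. Since $\mathbb E[W\varepsilon]=0$, both
$$\Delta=WW^\top-I\qquad\text{and}\qquad\xi=W\varepsilon$$
are blocks of $\Xi$. A subscript $i$ on these symbols means evaluation at $z_i$.

A *chain* of order $j$ is a kernel
$$f(z_1,\dots,z_j)=x^\top\Xi_1R_1\Xi_2\cdots R_{j-1}\Xi_j\,y,$$
where the vectors $x,y$ and the matrices $R_i$ are deterministic, possibly complex, and of norm at most $1$. Chains are canonical. The tensor product of two chains is a chain, with a rank-one matrix at the junction.

The bound $[f]^2\le j!\|f\|_2^2$ is useless when $j\asymp\log n$ and $d\asymp n$. We replace $j!$ by a polynomial. The idea that crossing terms are small is familiar from intrinsic freeness [2]. Here it is derived from fourth moments alone.

**Lemma 5.** Let $D\ge d_*+3K^4$ and let $f$ be a chain of order $j$.

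(a) $\|f\|_2^2\le K^8D^{j-1}$.

(b) If $D\ge D_0(K)$ and $j\le D^{1/9}$, then
$$\sum_\pi|\langle f,f^\pi\rangle|\le C(K)\,j^{16}\big(\|f\|_2^2+D^{j-2}\big).$$

*Proof.* Put $\mathcal T=\mathbb E[UU^\top\otimes UU^\top]$ and $\mathcal C=\mathbb E[\Xi\otimes\Xi]=\mathcal T-M\otimes M$. Splitting a matrix $A$ into its four blocks and using the Minkowski and Cauchy–Schwarz inequalities gives
$$\|\mathcal T\|=\sup_{\|A\|_F=1}\mathbb E(U^\top AU)^2\le d_*+3K^4\le D.$$
Both $\mathcal T$ and $M\otimes M$ are positive semidefinite, and $\|M\|\le K^2$. Hence $\|\mathcal C\|\le D$. Also $d+1\le D$, so an independent copy $U'$ of $U$ satisfies
$$\|U^\top U'\|_4\le K^2\sqrt D.\tag{3}$$

(a) The case $j=1$ follows from (M). For $j\ge2$,
$$\|f\|_2^2=(x\otimes\bar x)^\top\mathcal C(R_1\otimes\bar R_1)\mathcal C\cdots\mathcal C(y\otimes\bar y).$$
Viewed as a matrix, $\mathcal C(y\otimes\bar y)$ is $\mathbb E[\Xi yy^*\Xi]$. Its operator norm is at most $K^4$, so its Frobenius norm is at most $K^4\sqrt D$. The same holds at the other end. The remaining $j-2$ copies of $\mathcal C$ contribute at most $D^{j-2}$.

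(b) *Step 1: a tensor network.* The number $\langle f,f^\pi\rangle$ is the contraction of a network on the vertices $1,\dots,j$. Each vertex carries the tensor $\mathbb E[\Xi_{ab}\Xi_{cd}]$. Call its legs $a,b$ red and its legs $c,d$ blue. The tensor is symmetric within each colour.

Red edges form the path $1,2,\dots,j$, and blue edges form the path $\pi(1),\dots,\pi(j)$. Each edge carries a matrix of norm at most $1$. The four end legs carry vectors of norm at most $1$.

Orient every edge from its smaller to its larger endpoint. Treat the last red end leg as an output and the other three end legs as inputs. Each vertex then has one red input and one red output.

Contract the vertices in the order $1,\dots,j$. Each step applies the linear map from the inputs of that vertex to its outputs, tensored with the identity on all other open legs. So $|\langle f,f^\pi\rangle|$ is at most the product of the norms of these maps. We may also compose two consecutive steps before taking norms.

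Call a vertex *balanced* if it has one blue input and one blue output. Its map is then $\mathcal C$, of norm at most $D$.

*Step 2: an unbalanced vertex.* Its map is $v\mapsto\mathbb E[(v^\top U)U^{\otimes3}]-Mv\otimes M$, or the transpose of this map. For a real unit vector $v$, Hölder's inequality and (3) give
$$\big|\mathbb E[(v^\top U)U^{\otimes3}]\big|^2=\mathbb E\big[(v^\top U)(v^\top U')(U^\top U')^3\big]\le K^8D^{3/2}.$$
Also $|Mv\otimes M|\le K^4\sqrt D$. The norm of the map is therefore at most $2K^4D^{3/4}$, which is at most $D$ when $D\ge D_0$.

*Step 3: two balanced vertices.* Call $(i,i+1)$ a *break* if no blue edge joins $i$ and $i+1$. Suppose both vertices of a break are balanced. Their composite map acts on three tensor factors as $\mathcal C_{13}R\,\mathcal C_{12}$. Here the subscripts name the factors acted on, and $R$ is a contraction acting on factor 1, the red one. We claim that
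$$\|\mathcal C_{13}R\,\mathcal C_{12}\|\le(K^{12}+2)D^{3/2}.\tag{4}$$

Let $t_k$ be the positive eigenvalues of $\mathcal T$. Its orthonormal eigenvectors are symmetric matrices $A_k$. They satisfy $t_kA_k=\mathbb E[(U^\top A_kU)UU^\top]$ and $\mathbb E(U^\top A_kU)^2=t_k$. Cauchy–Schwarz and (3) give
$$\|A_k\|\le K^2t_k^{-1/2},\qquad \sum_kt_k^2=\mathbb E(U^\top U')^4\le K^8D^2.\tag{5}$$

Let $\mathcal T^+$ be the part of $\mathcal T$ with $t_k>\sqrt D$. These eigenvalues sum to at most $K^8D^{3/2}$. For $D\ge K^8$ we have $\|\mathcal C-\mathcal T^+\|\le\sqrt D$. Hence replacing both copies of $\mathcal C$ in (4) by $\mathcal T^+$ costs at most $2D^{3/2}$.

Let $\iota_lv$ be the tensor with $A_l$ in factors 1, 2 and $v$ in factor 3. Let $\iota'_kv$ have $A_k$ in factors 1, 3 and $v$ in factor 2. Each family consists of isometries with mutually orthogonal ranges, and
$$\mathcal T^+_{13}R\,\mathcal T^+_{12}=\sum_{t_k,t_l>\sqrt D}t_kt_l\,\iota'_k\,(\iota_k'^*R\,\iota_l)\,\iota_l^*,\qquad \iota_k'^*R\,\iota_l=A_lR^\top A_k .$$
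By (5), this is a block matrix whose $(k,l)$ block has norm at most $K^4\sqrt{t_kt_l}$. Its norm is thus at most $K^4\sum_{t_k>\sqrt D}t_k\le K^{12}D^{3/2}$. This proves (4).

*Step 4: counting.* By Steps 2 and 3, the composite map of any break has norm at most $CD^{7/4}$. Among $s$ breaks, at least $s/2$ are pairwise disjoint. So if $\pi$ has $s$ breaks and $D\ge D_0$,
$$|\langle f,f^\pi\rangle|\le D^j(C'D^{-1/8})^s .$$

The breaks cut $\{1,\dots,j\}$ into $s+1$ intervals. The blue path traverses each interval consecutively, forwards or backwards. The number of permutations with $s$ breaks is therefore at most
$$\binom{j-1}{s}(s+1)!\,2^{s+1}\le2(4j)^s.$$
For $D\ge D_0$ we have $4C'jD^{-1/8}\le1/2$. Hence the terms with $s\ge16$ sum to at most $Cj^{16}D^{j-2}$. There are at most $Cj^{15}$ other terms, and each is at most $\|f\|_2^2$. ∎

## 4. Kernels of fixed order

The higher-order influence functions of $\theta$ are the chains
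$$f_j=(-1)^{j-1}a^\top\Delta_1\cdots\Delta_{j-1}\xi_j .$$
Put $\phi_j=n^{-(j-1)/2}f_j$, and
$$S_j=\sqrt n\,\mathbb Uf_j=n^{j/2}\,\mathbb U\phi_j,\qquad S_{jk}=n\,\mathbb U(f_j\otimes f_k)=n^{(j+k)/2}\,\mathbb U(\phi_j\otimes\phi_k).$$

Splitting the arguments of a kernel $h$ into two nonempty groups makes $h$ an integral operator. Let $\|h\|_\square$ be the largest norm of these operators, with $\|h\|_\square=0$ for kernels of order one. Note that $\|h\|_\square\le\|h\|_2$.

In this section we assume (M) and $d=O(n)$, and all orders are fixed.

**Lemma 6.** $\|\phi_j\|_{q/2}=O(1)$, $\ \|\phi_j\|_\square\to0$, and $[\phi_j]^2=v_j+o(1)$.

*Proof.* Let $\gamma(z,z')=x^\top\Sigma^{-1}x'/\sqrt n$. Then $\|\gamma\|_q\le K^2\sqrt{d/n}$. As an integral operator, $\gamma$ has norm $n^{-1/2}$, because the coordinates of $W$ are orthonormal. Define
$$h_j=\alpha(z_1)\gamma(z_1,z_2)\cdots\gamma(z_{j-1},z_j)\varepsilon(z_j).$$
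Alternate factors involve disjoint variables. By Cauchy–Schwarz, the $L^{r/2}$ norm of any product of this shape is at most the product of the $L^r$ norms of its factors. So $\|h_j\|_{q/2}=O(1)$.

Expanding each $\Delta=WW^\top-I$ shows that $\phi_j-(-1)^{j-1}h_j$ is a finite sum of terms $\pm n^{-(j-i)/2}h_i$ with $i<j$. This proves the first claim and reduces the other two to $h_j$.

Since $q>4$, clipping a factor at $\pm\log n$ changes it by $o(1)$ in $L^4$. Clipping any set of factors therefore changes $h_j$ by $o(1)$ in $L^2$.

Given a split of the arguments, choose $i,i+1$ on opposite sides. Clip all factors except $\gamma(z_i,z_{i+1})$, and test against two unit functions. Integrate first over $z_i,z_{i+1}$ using the operator norm of $\gamma$, and then use Cauchy–Schwarz in the other variables. The result is at most $n^{-1/2}(\log n)^j$. So $\|h_j\|_\square\to0$.

If $\pi$ is neither the identity nor the reversal, it has a break $(i,i+1)$. Then $\gamma(z_i,z_{i+1})$ is the only factor of $h_jh_j^\pi$ that contains both variables. The same argument gives $\langle h_j,h_j^\pi\rangle\to0$. The identity and the reversal give the two terms of $v_j$. For $j=1$ they coincide and give $v_1$. ∎

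The next lemma is a moment argument in the tradition of de Jong [8].

**Lemma 7.** Along any subsequence on which $v_1,\dots,v_J$ converge, $(S_1,\dots,S_J)$ converges in law to independent centred normal variables with the limiting variances. Moreover,
$$\|S_jS_k-S_{jk}-1_{j=k}v_j\|_1\to0 .$$

*Proof.* Clip $\phi_j$ at $\pm\log n$ and recentre it in each argument. By Lemma 6 this changes it by $o(1)$ in $L^2$. By (2), $S_j$ and $S_{jk}$ change by $o(1)$ in $L^2$. So we may assume that $|\phi_j|\le2^j\log n$, keeping the last two conclusions of Lemma 6.

Expand a mixed moment of these statistics according to which sample indices coincide. If an index occurs once, the term vanishes. The remaining patterns in which some index occurs at least three times contribute $O(n^{-1/2}(\log n)^C)$. In all other patterns every index occurs exactly twice.

Such a pattern defines a loopless multigraph whose vertices are the factors $\phi_j$. It contributes $1+o(1)$ times the corresponding integral. By repeated Cauchy–Schwarz, an integral in which each variable occurs in exactly two factors is at most the product of their $L^2$ norms.

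Suppose some vertex $\phi$ has two distinct neighbours, one of them $\phi'$. Integrating out the variables shared by $\phi$ and $\phi'$ gives a kernel of norm at most $\|\phi\|_\square\|\phi'\|_2=o(1)$. That pattern is negligible.

What remains are the perfect matchings of factors of equal order. Each matched pair contributes $[\phi_j]^2$, and the two factors of a single $S_{jk}$ cannot be matched with each other. For the $S_j$ this is Wick's formula, which gives the normal limit. It also gives, up to $o(1)$,
$$\mathbb ES_j^2S_k^2=v_jv_k+2\cdot1_{j=k}v_j^2,\qquad \mathbb ES_jS_kS_{jk}=\mathbb ES_{jk}^2=v_jv_k+1_{j=k}v_j^2 .$$
So $S_jS_k-S_{jk}$ has mean $1_{j=k}v_j+o(1)$ and variance $o(1)$. ∎

## 5. Proof of Theorem 1

Choose $\rho_1\in(\rho,1)$ and $\tau\in(0,\frac12)$ with $\sqrt{\rho_1}<1-\tau$, and put $C_\rho=3/\tau$. Apply Lemma 5 with $D=\rho_1n$. For orders $j\le2m$ we have $j\le D^{1/9}$ and $(n)_j\ge n^j/2$. By (2), any chains $f,f'$ of orders $j,k\le m$ satisfy
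$$\sqrt n\,\|\mathbb Uf\|_2\le Cj^8\rho_1^{j/2},\qquad n\,\|\mathbb U(f\otimes f')\|_2\le C(j+k)^8\rho_1^{(j+k)/2}.\tag{6}$$
The second bound uses $\|f\otimes f'\|_2^2\le K^{16}D^{j+k-2}$.

**Expansion.** Let $B=\Sigma^{1/2}\Omega\Sigma^{1/2}$, $A=I-B$ and $e_l=\Sigma^{1/2}(b_l-\beta)$. The recursion becomes
$$e_l=Ae_{l-1}+B\big(\xi(Z_{i_l})-\Delta(Z_{i_l})e_{l-1}\big).$$
Define $F_0=a^\top A^me_0$ and, for $1\le j\le m$,
$$F_j=(-1)^{j-1}\!\!\sum_{k_0+\dots+k_j=m-j}\!\!a^\top A^{k_0}B\Delta_1A^{k_1}B\cdots\Delta_{j-1}A^{k_{j-1}}B\,(\xi_j-\Delta_jA^{k_j}e_0).$$
Unrolling the recursion and averaging over tuples gives
$$\hat\theta-\theta=\sum_{j=0}^m\mathbb UF_j,\qquad \hat V=n(\hat\theta-\theta)^2-n\sum_{j,k=0}^m\mathbb U(F_j\otimes F_k).\tag{7}$$
The second identity holds because $\hat V$ is unchanged when $\theta$ is subtracted from every $\theta_{\mathbf i}$. By (S), $|F_0|\le ne^{-\lambda m}\le n^{-2}$.

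**Comparison of $F_j$ with $f_j$.** Let $R=R(\zeta)=(\zeta-A)^{-1}B$. Expanding in powers of $1/\zeta$ shows that
$$F_j=\frac{(-1)^{j-1}}{2\pi i}\oint_{|\zeta|=2}\zeta^m\,a^\top R\Delta_1R\cdots\Delta_{j-1}R\Big(\frac{\xi_j}{\zeta-1}-\Delta_j(\zeta-A)^{-1}e_0\Big)\,d\zeta .$$
The spectrum of $A$ lies in $[0,1-\lambda]$. Shrink the contour to $|\zeta|=1-\tau\lambda$. The only pole crossed is $\zeta=1$. Since $R(1)=I$, it contributes exactly $f_j$.

On the smaller circle, each eigenvalue $\mu\in[\lambda,1]$ of $B$ satisfies $|\zeta-1+\mu|\ge\mu-\tau\lambda\ge(1-\tau)\mu$. So $\|R\|\le(1-\tau)^{-1}$.

The last bracket is the top block of $\Xi_jy$ for a vector $y$ with $|y|\le(1+n)/(\tau\lambda)\le n^2$. Also $|\zeta|^m\le n^{-3}$. Therefore $F_j-f_j$ equals $n^{-1}(1-\tau)^{-j}$ times an average of chains of order $j$.

**Conclusion.** Insert this into (7) and use (6). All the resulting series converge because $\sqrt{\rho_1}<1-\tau$. For each fixed $J$ we obtain
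$$\Big\|\sqrt n(\hat\theta-\theta)-\sum_{j\le J}S_j\Big\|_2+\Big\|\hat V-\sum_{j,k\le J}(S_jS_k-S_{jk})\Big\|_1\le\epsilon_J+\frac Cn,\tag{8}$$
where $\epsilon_J\to0$ as $J\to\infty$, independently of $n$. So far only $q=4$ has been used.

By Lemmas 6 and 7, $\sum_{j\le J}S_j$ is asymptotically normal with second moment $V_J+o(1)$. The double sum in (8) equals $V_J+o(1)$ in $L^1$. By (1), $V-V_J\le2K^4\rho^J/(1-\rho)$. Let $n\to\infty$ and then $J\to\infty$. ∎

## 6. Proof of Theorem 2

For unbiased estimators, $V_J$ is a bound of Bhattacharyya type [3]. To handle all estimators we use mixtures of product laws, as in [17]. We construct a one-parameter path of mixtures whose first derivative reproduces the influence functions of all orders up to $J$.

We may assume $J\ge2$. Constants may depend on $J$. Put $\delta=n^{-1/(8J)}$. The path parameter ranges over $0\le s\le n^{-1/4}=\delta^{2J}$, and all estimates are uniform in $s$.

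### Step 1. A random perturbation

Let $\chi$ be the indicator of the event
$$\{|W|\le\sqrt n\log n,\ |\alpha|\le\log n,\ |\varepsilon|\le\log n\}.$$
This event has probability tending to one. Let $\bar\Delta$ and $\bar\xi$ be the centred versions of $\chi WW^\top$ and $\chi W\varepsilon$. Put
$$H_k=\bar\Delta_1\cdots\bar\Delta_k\bar\xi_{k+1},\qquad\bar\phi_j=(-1)^{j-1}n^{-(j-1)/2}a^\top H_{j-1}.$$

The kernels $\phi_j$ and $\bar\phi_j$ are obtained by centring $(-1)^{j-1}h_j$ and $(-1)^{j-1}h_j\chi^{\otimes j}$ in each argument. Since $\|h_j\|_{q/2}=O(1)$, we have $\|\bar\phi_j-\phi_j\|_2\to0$. Lemma 5(a) also holds for chains built from $\chi U$, with the same proof.

Let $u=(u_1,\dots,u_{J-1})$ consist of independent $N(0,I_d/n)$ vectors. All moments of $|u|$ are bounded because $d=O(n)$. Choose numbers $w_l$ solving the Vandermonde system
$$\delta\sum_{l=1}^{J-1}w_l(l\delta)^k=(-1)^{k+1},\qquad 0\le k\le J-2.\tag{9}$$
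Then $|w_l|\le C\delta^{-(J-1)}$. Define the bounded mean-zero function
$$g_s=\sum_l\Big(\delta\,a^\top\bar\Delta u_l+\frac{l\delta}2\,u_l^\top\bar\Delta u_l\Big)+s\Big(a+\sum_lw_lu_l\Big)^{\!\top}\bar\xi .$$
By (M), $\|g_s\|_2\le C\delta(1+|u|^2)$. Here and below, norms of kernels are taken with $u$ fixed.

### Step 2. Integration by parts

Consider a polynomial functional $G(g)=\sum_k\langle p_k,g^{\otimes k}\rangle$, a finite sum with symmetric $p_k\in L^2(P^k)$. Its $j$th derivative acts on kernels $h$ of order $j$ by
$$\partial^jG(g)[h]=\sum_{k\ge j}(k)_j\,\langle p_k,h\otimes g^{\otimes(k-j)}\rangle .$$

**Claim.** There are canonical kernels $\psi_j$, depending on $(s,u)$ but not on $G$, such that
$$\frac d{ds}\mathbb E_uG(g_s)=\sum_{j=1}^{J+1}n^{-(j-1)/2}\,\mathbb E_u\,\partial^jG(g_s)[\psi_j],\qquad\|\psi_j-1_{j\le J}\phi_j\|_2\le o(1)(1+|u|).\tag{10}$$

To prove it, abbreviate $\mathcal D_j[h]=\mathbb E_u\partial^jG(g_s)[h]$. Differentiating in $s$ gives
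$$\frac d{ds}\mathbb E_uG(g_s)=\mathcal D_1[a^\top H_0]+\sum_lw_l\mathcal D_1[u_l^\top H_0].$$
We have $\nabla_{u_l}g_s=\delta\bar\Delta a+sw_l\bar\xi+l\delta\,\bar\Delta u_l$. All functions involved are polynomials in $u$, so Gaussian integration by parts gives
$$\mathcal D_{k+1}[u_l^\top H_k]=\frac1n\,\mathcal D_{k+2}\big[\delta\,a^\top H_{k+1}+sw_l\,\bar\xi^\top H_k+l\delta\,u_l^\top H_{k+1}\big].$$
In $\bar\xi^\top H_k$, the first factor is evaluated at a new argument. Applying this identity $J$ times yields
$$\mathcal D_1[u_l^\top H_0]=\sum_{k=0}^{J-1}\frac{(l\delta)^k}{n^{k+1}}\mathcal D_{k+2}\big[\delta\,a^\top H_{k+1}+sw_l\bar\xi^\top H_k\big]+\frac{(l\delta)^J}{n^J}\mathcal D_{J+1}[u_l^\top H_J].$$

Multiply by $w_l$ and sum over $l$. By (9), the terms $a^\top H_{k+1}$ with $k\le J-2$ contribute $\bar\phi_j$ to $\psi_j$, for $j=2,\dots,J$. The term $a^\top H_0$ is $\bar\phi_1$.

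Every other contribution to $\psi_j$ is $n^{-(j-1)/2}$ times a chain of order $j$, multiplied by one of
$$\delta w_l(l\delta)^{J-1},\qquad sw_l^2(l\delta)^k,\qquad w_l(l\delta)^J|u_l| .$$
Each of these is $O(\delta(1+|u|))$. Lemma 5(a) now proves (10).

### Step 3. Probability laws

The function $1+g_s$ need not be nonnegative. Let $\tilde g_s$ be $g_s$ clipped at $\pm\sqrt\delta$ and then recentred. Since $|\tilde g_s|\le2\sqrt\delta$, the law $Q_{s,u}=(1+\tilde g_s)P$ belongs to $\mathcal N$.

Call a function of $u$ *negligible* if each of its moments decays faster than every power of $n$. We show that
$$\|g_s-\tilde g_s\|_2\quad\text{and}\quad(1+\|g_s-\tilde g_s\|_1)^n-1\quad\text{are negligible.}\tag{11}$$

Put
$$\nu(u,z)=\Big(|u|^2+\chi\sum_l(u_l^\top W)^2\Big)^{1/2},\qquad\varrho=(\nu-\log^2n)_+ .$$
Pointwise, $|g_s|\le C\delta(\log^2n+\nu^2)$. Since $\delta\log^4n=o(\sqrt\delta)$, it follows that $(|g_s|-\sqrt\delta)_+\le C\delta\varrho^2$. Hence
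$$\|g_s-\tilde g_s\|_1\le C\delta\|\varrho\|_2^2,\qquad\|g_s-\tilde g_s\|_2\le C\delta\|\varrho\|_4^2 .$$

For fixed $z$, the function $\nu$ has mean $O(\log n)$ and is $O(\sqrt n\log n)$-Lipschitz in $u$. Gaussian concentration gives
$$\mathbb P_u(\varrho>t)\le\exp\{-(\log^2n+t)^2/(C\log^2n)\},\qquad t\ge0,$$
uniformly in $z$. By Fubini's theorem, $\|\varrho\|_4$ and $\|\varrho\|_2$ are negligible.

The function $r(u)=\|\varrho\|_2$ is $\sqrt2$-Lipschitz, because $\nu(\cdot,z)$ is a norm and $\mathbb E\chi WW^\top\preceq I$. Thus $\mathbb P_u(|r-\mathbb E_ur|>t)\le2e^{-nt^2/4}$. Since $\delta\to0$ and $n(\mathbb E_ur)^2\to0$, we get $\mathbb E_ue^{Cn\delta r^2}=O(1)$ for every fixed $C$. Finally,
$$(1+\|g_s-\tilde g_s\|_1)^n-1\le Cnr^2e^{Cn\delta r^2},$$
and Cauchy–Schwarz proves (11).

### Step 4. How fast the parameter moves

By (M), $\|\mathbb E[g\Xi]\|\le K^2\|g\|_2$. So for a law $Q=(1+g)P$ with $\|g\|_2$ small,
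$$\theta(Q)-\theta(P)=a^\top(I+\mathbb E[g\Delta])^{-1}\mathbb E[g\xi]=\sum_{k\ge1}\langle f_k,g^{\otimes k}\rangle .$$
Define
$$\Theta(g)=\theta(P)+\sum_{k=1}^{8J}\langle f_k,g^{\otimes k}\rangle,\qquad\vartheta(s)=\mathbb E_u\Theta(g_s).$$

Integrating $k-j$ arguments of $f_k$ against $g$ leaves $(K^2\|g\|_2)^{k-j}$ times a chain of order $j$. By Lemma 5(a),
$$\Big|n^{-(j-1)/2}\partial^j\Theta(g)[h]-\sum_\pi\langle\phi_j,h^\pi\rangle\Big|\le C\|g\|_2(1+\|g\|_2)^{8J}\|h\|_2 .\tag{12}$$
Apply (10) to $\Theta$, and use (12) and Lemma 6. This gives $\vartheta'(s)=V_J+o(1)$, so
$$\vartheta(s)-\vartheta(0)=s(V_J+o(1)).\tag{13}$$

The derivative of $g_s$ in any unit direction of $u$ has $L^2(P)$ norm at most $C\delta(1+|u|)$. By (12) with $j=1$ and the Gaussian Poincaré inequality, $\operatorname{Var}_u\Theta(g_s)\le C\delta^2/n$.

By (11) and (12), $\Theta(g_s)-\Theta(\tilde g_s)$ is negligible. The tail of the series gives $|\theta(Q_{s,u})-\Theta(\tilde g_s)|\le C\delta^{(8J+1)/2}=o(n^{-1/2})$. Together these yield
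$$\mathbb E_u\big(\theta(Q_{s,u})-\vartheta(s)\big)^2=o(1/n).\tag{14}$$

### Step 5. How fast a statistic can move

Let $T$ be a statistic with $|T|\le1$. Set $\mu_T(s)=\mathbb E_u\mathbb E_{Q_{s,u}}T$, and consider the polynomial functional
$$G(g)=\int T\prod_{i\le n}(1+g(z_i))\,dP^n .$$
Its derivatives are
$$\partial^jG(g)[h]=\int T\sum_{i_1,\dots,i_j\text{ distinct}}h(z_{i_1},\dots,z_{i_j})\prod_{\text{other }i}(1+g(z_i))\,dP^n .$$
Since $\|1+\tilde g_s\|_1=1$, replacing $g_s$ by $\tilde g_s$ changes this by at most
$$n^j\|h\|_1\big\{(1+\|g_s-\tilde g_s\|_1)^n-1\big\}.$$
By (11), the change is negligible for $h=\psi_j$. It is also negligible for $G$ itself, which is the case $j=0$.

Write $Q=Q_{s,u}$. Then
$$\sum_jn^{-(j-1)/2}\partial^jG(\tilde g_s)[\psi_j]=\sqrt n\,\mathbb E_Q[T\Lambda],\qquad\Lambda=\sum_{j=1}^{J+1}\frac{(n)_j}{n^{j/2}}\,\mathbb U\Big(\frac{\psi_j}{(1+\tilde g_s)^{\otimes j}}\Big).$$
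The kernels in $\Lambda$ are canonical under $Q$, because the $\psi_j$ are canonical under $P$. So $\mathbb E_Q\Lambda=0$. By (2), (10) and Lemma 6,
$$\mathbb E_u\mathbb E_Q\Lambda^2\le(1-2\sqrt\delta)^{-J-1}\sum_j\mathbb E_u[\psi_j]^2=V_J+o(1).$$
Apply Cauchy–Schwarz and integrate (10) in $s$. We obtain
$$|\mu_T(s)-\mu_T(0)|\le s\sqrt{n(V_J+o(1))}\,\sup_{Q\in\mathcal N}\operatorname{sd}_Q(T)+o(n^{-1/2}).\tag{15}$$

### Step 6. Conclusion

Let $\mathcal R=\sup_{Q\in\mathcal N}n\,\mathbb E_Q(T-\theta(Q))^2$. We may assume that $\mathcal R\le V_J=O(1)$. On $\mathcal N$ we have $|\theta(Q)-\theta(P)|\le1$. So clipping $T-\theta(P)$ to $[-1,1]$ does not increase the risk, and we may apply (15) to the clipped statistic.

Its bias and standard deviation are at most $\sqrt{\mathcal R/n}$ on $\mathcal N$. Take $s=n^{-1/4}$. Then (13)–(15) give
$$s(V_J+o(1))\le s\sqrt{(V_J+o(1))\mathcal R}+O(n^{-1/2}).$$
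Hence $\mathcal R\ge V_J-o(1)$.

For the second assertion, take $s=(nV_J)^{-1/2}$. Apply (15) to the test $1\{T>(\vartheta(0)+\vartheta(s))/2\}$, whose standard deviation is at most $1/2$. Its means under the two mixtures differ by at most $1/2+o(1)$. So under one of the mixtures, $T$ falls on the wrong side of the midpoint with probability at least $1/4-o(1)$. On that event, (13) and (14) give
$$|T-\theta(Q_{\cdot,u})|\ge(\tfrac12-o_P(1))\sqrt{V_J/n}.$$
This proves the theorem. ∎

## 7. The corollaries, and computation

**Proof of Corollary 3.** (a) Theorem 2 and (1) give $\mathcal R_n\ge V-o(1)$.

For the upper bound, take any sequence $Q\in\mathcal N$. Then
$$\|\Sigma^{1/2}\Sigma_Q^{-1}\Sigma^{1/2}-I\|\to0,\qquad|\Sigma^{1/2}(\beta_Q-\beta)|\to0.$$
So $Q$ satisfies (M) with constant $2K$, and $d_*(Q)/d_*(P)\to1$. Each of $\alpha,\varepsilon,\gamma$ changes by $o(1)$ in $L^4(P)$. Hence each $h_j$ changes by $o(1)$ in $L^2$, and each $v_j$ changes by $o(1)$. By (1), $V(Q)=V(P)+o(1)$.

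Now apply Theorem 1 along $Q$. An admissible tuning always exists: $\Omega=\Sigma^{-1}/2$ and $b_0=\beta$, both computed at $P$, with $m=\lfloor n^{1/10}\rfloor$.

(b) Let $\Phi(A)=\mathbb E[(W^\top AW)WW^\top]$. This operator on symmetric matrices is positive semidefinite, has norm $d_*$, and preserves the semidefinite order. By (N), for $j\ge2$,
$$n^{j-1}v_j\ge\big\langle\mathbb E[\alpha^2WW^\top],\Phi^{j-2}\mathbb E[\varepsilon^2WW^\top]\big\rangle\ge\kappa^2\langle I,\Phi^{j-2}I\rangle .$$

Replacing $A$ by $(A^2)^{1/2}$ does not decrease $\mathbb E(W^\top AW)^2$. So $\Phi$ has a top eigenvector $A\succeq0$ with $\|A\|_F=1$. As in (5), $\|A\|\le K^2/\sqrt{d_*}$. Since $1\le\|A\|\operatorname{tr}A$, we get $\operatorname{tr}A\ge\sqrt{d_*}/K^2$. Therefore $\langle I,\Phi^{j-2}I\rangle\ge d_*^{j-2}(\operatorname{tr}A)^2$ gives
$$v_j\ge\kappa^2K^{-4}(d_*/n)^{j-1}.$$
Thus $\liminf V_J\ge(J-1)\kappa^2K^{-4}$ for every $J$, and Theorem 2 applies with $J$ arbitrarily large. For an interval, apply it to the midpoint. ∎

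**Proof of Corollary 4.** We use the fourth-moment case of Tikhomirov's theorem [18]. Let $\eta_1,\dots,\eta_N$ be i.i.d., centred and isotropic in $\mathbb R^p$, with $N\ge2p$. Suppose all unit marginals have $L^4$ norm at most $L$. Then, for an absolute constant $C$ and with probability at least $1-1/p$,
$$\Big\|\frac1N\sum_i\eta_i\eta_i^\top-I\Big\|\le C\Big(\frac{\max_i|\eta_i|^2}N+L^2\sqrt{\frac pN}\,\log^4\frac Np\Big).$$

Let $N=C_0d+\lceil\sqrt n\rceil$. For a block of $N$ observations, put
$$\Gamma(t)=N^{-1}\sum_iW_iW_i^\top1\{|W_i|^2\le tN\}.$$
Its mean lies between $(1-K^4d/(tN))I$ and $I$. Whiten the truncated vector, multiply it by a random sign, and pad it with independent signs to dimension $\max(d,\lceil\sqrt N\rceil)$. The theorem then gives an absolute constant $C_1\ge1$ with the following property. For fixed $t$ and $C_0\ge C(K,t)$,
$$\|\Gamma(t)-I\|\le C_1t+\tfrac14$$
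with probability tending to one. We use this for $t_0=1/(4C_1)$ and for $t=2$.

Take three blocks of size $N$. Let $\hat\Sigma_1,\hat\Sigma_2$ be the sample Gram matrices of the first two. Since $\Gamma(t_0)\succeq I/2$, both dominate $\Sigma/2$ with probability tending to one. For a point $X$ of the third block, set
$$\ell(X)=\max_{k=1,2}X^\top\hat\Sigma_k^{-1}X.$$
Then $\ell(X)\le2|W|^2$.

In the other direction, Cauchy–Schwarz gives
$$X^\top\hat\Sigma_k^{-1}X\ge|W|^4\big/\big(W^\top\Sigma^{-1/2}\hat\Sigma_k\Sigma^{-1/2}W\big).$$
Given $W$, Chebyshev's inequality shows that the denominator exceeds $2|W|^2$ for both $k$ with probability at most $K^8/N^2$. By a union bound, $\ell(X)\ge|W|^2/2$ throughout the third block, with probability tending to one.

Let $\hat\Sigma_3=N^{-1}\sum X_iX_i^\top1\{\ell(X_i)\le N\}$, summed over the third block. After whitening, it lies between $\Gamma(t_0)$ and $\Gamma(2)$. So $\Omega=\hat\Sigma_3^{-1}/2$ satisfies the first part of (S), with an absolute constant $\lambda$. Let $b_0$ be least squares on the first block. Then
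$$|\Sigma^{1/2}(b_0-\beta)|\le2\Big|N^{-1}\sum_i\xi_i\Big|=O_P(1).$$

Now condition on the three blocks. In case (a), $n'\asymp n$ and $\limsup d_*/n'\le\rho$, so Theorem 1 applies. In case (b), $n'/n\to1$. Lemma 5(a), with $D=d_*+3K^4=o(n)$, gives $\|S_j\|_2\to0$ for each $j\ge2$. Then (8) gives the expansion, using only fourth moments. ∎

**Computation.** When $m=O(\log n)$, colour coding [1, 9] approximates $\hat\theta$ and $\hat V$ in polynomial time. First subtract $c^\top b_0$ from every $\theta_{\mathbf i}$, so that the target has size at most $n$.

Draw $m$ disjoint random blocks of size $b=\lfloor n/m\rfloor$. Average $\theta_{\mathbf i}$ over the tuples that use each block once, in any order. Each update is an affine map, so dynamic programming over sets of blocks computes this average in $2^m\operatorname{poly}(n)$ operations. Its conditional mean given the data is the full U-statistic.

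By the Hoeffding decomposition, the variance of its order-$j$ component exceeds that of the full U-statistic by the factor $(n)_j/((m)_jb^j)\le(2e)^j$. The average over disjoint pairs is treated in the same way with $2m$ blocks, and its full U-statistic has variance $O(n)$ by Section 5. So averaging $n^4(2e)^{2m}$ independent draws changes $\sqrt n\,\hat\theta$ and $\hat V$ by $o_P(1)$.

## 8. Limitations

The estimator reaches the exact threshold under the weak conditioning assumption (S). With no information at all about $\Sigma$, Corollary 4 spends $O(d)$ observations on a preconditioner, and I do not know whether this loss is necessary.

The results are asymptotic. Unlike [5, 6], they include no Berry–Esseen rate, and the polynomial running time has a large exponent. Above the threshold we prove that the rate is slower than $n^{-1/2}$, but we do not identify it.
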